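\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{nolabel}{Theorem {\ref{result}}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notations}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cores}{cor}

\begin{document}

\title[Cyclic algebras and the 4-torsion of the Brauer group]{Cyclic algebras generate the 4-torsion of the Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $4$-torsion of the Brauer group of an arbitrary field is shown to be generated by cyclic
algebras of degree $4$. This solves a problem of Auel, Brussel, Garibaldi and Vishne. More
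generally, the $n$-torsion is generated by cyclic algebras of degree $n$ whenever the $n$-th
roots of unity generate an extension of degree at most $3$.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a field and $n$ a positive integer. A question which goes back to Albert
(\cite{albert}, p.~126, see \cite{abgv}, Problem 3.1) asks whether the $n$-torsion subgroup
$\Br(F)[n]$ of the Brauer group is generated by cyclic algebras of degree $n$. This paper answers
it for $n=4$ over every field, and for every $n$ over fields with small cyclotomic extensions.\par
The basic positive result requires roots of unity.

\begin{theorem}\label{ms} {\bf (Merkurjev--Suslin)}
If $F$ contains a primitive $n$-th root of unity, then $\Br(F)[n]$ is generated by cyclic algebras
of degree $n$.
\end{theorem}
\begin{proof}
See \cite{ms}, or \cite{gs}, Chapter 8.
\end{proof}

Without roots of unity, Merkurjev \cite{merk83} obtained the same conclusion when $n$ is a
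\emph{prime} and $[F(\mu_n):F]\leq 3$. Matzri \cite{matzri}, building on Vishne \cite{vishne},
settled the case $n=5$. For a prime power $n=p^r$, with $\sqrt{-1}\in F$ if $p=2$, Merkurjev
\cite{merk85} found generators of index at most $n^{n/p}$; see the account in \cite{abgv}, \S 3.
None of these results covers $n=4$ when $-1$ is not a square. This case is Problem 3.3 of
\cite{abgv}, where even the generation of $\Br(F)[4]$ by arbitrary algebras of degree $4$ is recorded
as open (Problem 3.4).\par
We remove the primality assumption from the theorem of \cite{merk83}.

\begin{nolabel}
Let $F$ be a field and $n$ a positive integer. Suppose that $[F(\mu_q):F]\leq 3$ for each prime power
$q$ which divides $n$ and is invertible in $F$. Then $\Br(F)[n]$ is generated by cyclic algebras of
degree $n$.\par
In particular, $\Br(F)[4]$ is generated by cyclic algebras of degree $4$ for every field $F$.
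\end{nolabel}

It follows that Albert's question has a positive answer over all fields when $n$ divides $60$, and
for all $n$ over any field containing $\R$. We make no claim about the cases left out by the
hypothesis, such as $n=8$ with $[F(\mu_8):F]=4$.\par
When $n$ is prime, the degree of $F(\mu_n)/F$ is prime to $n$. Every class of $\Br(F)[n]$ is then the
corestriction of a class of $\Br(F(\mu_n))[n]$, and one concludes by a lemma of Bass--Tate type. For a
prime power this corestriction need not be surjective, as the example $F=\R$, $n=4$ shows. We control
its cokernel by applying Hilbert's Theorem 90 in weight two to a coflasque resolution of the dual of
$\mu_n$. The tools are classical, and only their application to this problem is claimed as new.
Coflasque resolutions are due to Colliot-Th\'el\`ene and Sansuc \cite{cts}. Descriptions of Galois
cohomology by corestrictions of symbols, close to our Lemma \ref{cores}, go back to Merkurjev
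\cite{merk85} and Kahn \cite{kahn}.\par
Section \ref{twisted} expresses cyclic algebras by cohomology with twisted coefficients. Section
\ref{symbols} collects the facts on symbols that we need, and section \ref{resolutions} constructs the
resolution. Section \ref{main} contains the proof of the main Theorem, its consequences, and an explicit
set of generators for $n=4$.

\begin{notation}
The letter $p$ denotes a prime which is invertible in the fields under consideration, and
$\Z_p(1)=\varprojlim \mu_{p^r}$.\par
A \emph{Galois module} over $F$ is a finitely generated $\Z_p$-module $M$ with a continuous action of the
absolute Galois group of $F$. We set $M(j)=M\otimes_{\Z_p}\Z_p(1)^{\otimes j}$. We say that $M$ is
\emph{split} by a Galois extension $K/F$ if the action factors through $\Gal(K/F)$.\par
$H^j(F,M)$ is the cohomology of continuous cochains, as in \cite{tate}, \S 2. For finite $M$ it is the
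usual Galois cohomology. A short exact sequence of Galois modules with finite quotient has a continuous
set-theoretic section, so it induces a long exact sequence.\par
For $b\in F^{\times}$, the Kummer class of $b$ is written $(b)\in H^1(F,\Z_p(1))$. The corestriction along
a finite separable extension $K/F$ is written $\cores_{K/F}$.
\end{notation}

\section{Cyclic algebras and twisted coefficients}\label{twisted}

We first fix what is meant by a cyclic algebra, and then place Albert's question among similar
questions on finite Galois modules.

\begin{definition}
Let $\chi\in H^1(F,\Z/n)$ and $b\in F^{\times}$. Let $L$ be the Galois $F$-algebra with group $\Z/n$ given
by $\chi$, and $\sigma$ the automorphism of $L$ corresponding to $1$. The \emph{cyclic algebra}
$(\chi,b)$ is
$$L\oplus Ly\oplus\dots\oplus Ly^{n-1},\qquad y^n=b,\qquad yx=\sigma(x)y\quad (x\in L).$$
\end{definition}

It is a central simple algebra of degree $n$. If $\chi$ has order $m$, it is a matrix algebra over a
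cyclic algebra of degree $m$ built on a cyclic field extension. So it makes no difference in
Albert's question whether one takes cyclic algebras of degree $n$ or of degree dividing $n$.

\begin{lemma}\label{cup}
If $n$ is invertible in $F$, then $\Br(F)[n]\cong H^2(F,\mu_n)$, and the class of $(\chi,b)$ corresponds, up
to a universal sign, to the cup product of $\chi$ with the Kummer class of $b$.
\end{lemma}
\begin{proof}
See \cite{gs}, \S\S 4.4 and 4.7.
\end{proof}

\begin{theorem}\label{charp} {\bf (Albert, Teichm\"uller)}
If $F$ has positive characteristic and $q$ is a power of the characteristic, then $\Br(F)[q]$ is generated
by cyclic algebras of degree $q$.
\end{theorem}
\begin{proof}
See \cite{gs}, \S 9.1.
\end{proof}

\begin{definition}
Let $M$ be a finite Galois module and $j\geq 1$. An element of $H^j(F,M(j))$ is \emph{decomposable} if it is a
sum of classes
$$\xi\cup(b_2)\cup\dots\cup(b_j),\qquad \xi\in H^1(F,M(1)),\quad b_2,\dots,b_j\in F^{\times}.$$
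\end{definition}

Let $q=p^r$ and consider
\begin{equation}\label{dual}
M_q=\Hom(\mu_q,\Z/q).
\end{equation}
This module is split by $F(\mu_q)$. Evaluation gives canonical isomorphisms $M_q(1)=\Z/q$ and
$M_q(2)=\mu_q$. By Lemma \ref{cup}, the decomposable elements of $H^2(F,M_q(2))=\Br(F)[q]$ are exactly the
sums of classes of cyclic algebras of degree $q$.

\section{Symbols}\label{symbols}

For a field $E$, write $K_j^M(E)$ for its $j$-th Milnor $K$-group. The three statements of this section are
known. We include the short proofs of the last two.

\begin{theorem}\label{normresidue} {\bf (Norm residue theorem)}
For all $j,r\geq 1$, the rule $\{x_1,\dots,x_j\}\mapsto(x_1)\cup\dots\cup(x_j)$ defines an isomorphism
$$K_j^M(E)/p^r\longrightarrow H^j(E,\mu_{p^r}^{\otimes j}).$$
\end{theorem}
\begin{proof}
For $j=2$ this is \cite{ms}. The general case is due to Rost and Voevodsky, see \cite{voevodsky}.
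\end{proof}

\begin{remark}
We only use surjectivity, and the statements on the Brauer group only need the case $j=2$.
\end{remark}

\begin{lemma}\label{h90} {\bf (Hilbert 90)}
For $j\geq 1$, the $\Z_p$-module $H^{j+1}(E,\Z_p(j))$ is torsion free.
\end{lemma}
\begin{proof}
Multiplication by $p$ on $\Z_p(j)$ gives the exact sequence
\begin{multline*}
H^j(E,\Z_p(j))\longrightarrow H^j(E,\mu_p^{\otimes j})\\
\longrightarrow H^{j+1}(E,\Z_p(j))\stackrel{p}{\longrightarrow}H^{j+1}(E,\Z_p(j)).
\end{multline*}
Cup products of Kummer classes are defined with coefficients in $\Z_p(j)$. By Theorem \ref{normresidue}
the first map is therefore surjective, and so the last one is injective.
\end{proof}

The next lemma originates in \cite{basstate}; for its use in cubic extensions see \cite{merk83}.

\begin{lemma}\label{bt}
Let $K/F$ be a field extension of degree at most $3$. For $j\geq 1$, the group $K_j^M(K)$ is generated by
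the symbols $\{u,b_2,\dots,b_j\}$ with $u\in K^{\times}$ and $b_2,\dots,b_j\in F^{\times}$.
\end{lemma}
\begin{proof}
There is nothing to prove for $j=1$. The case $j>2$ follows by induction, applying the case $j=2$ to the
last two entries of a symbol. So let $N\subset K_2^M(K)$ be the subgroup generated by the symbols
$\{u,b\}=-\{b,u\}$ with $b\in F^{\times}$. We show that $\{x,y\}\in N$ for all $x,y\in K^{\times}$, and we may
assume that $x\notin F$.\par
The four elements $1,x,y,xy$ are linearly dependent over $F$. Hence
$$y\,(c'+d'x)=c+dx$$
for some $c,d,c',d'\in F$ which are not all zero. As $1$ and $x$ are linearly independent and $y\neq 0$,
both $c+dx$ and $c'+d'x$ are nonzero. By bilinearity it is enough to treat $\{x,c+dx\}$.\par
If $d=0$, this symbol lies in $N$. If $c=0$, the relation $\{x,-x\}=0$ gives $\{x,dx\}=\{x,-d\}\in N$. In
the remaining case put $e=-d/c$. The relation $\{ex,1-ex\}=0$ gives
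$$\{x,c+dx\}=\{x,c\}+\{x,1-ex\}=\{x,c\}+\{1-ex,e\},$$
which belongs to $N$.
\end{proof}

\section{Permutation resolutions}\label{resolutions}

In this section $G$ is a group of prime order $\ell$, which may be equal to $p$. A \emph{lattice} is a
$\Z_p[G]$-module which is free of finite rank over $\Z_p$.

\begin{definition}
A \emph{permutation lattice} is a lattice of the form $\Z_p^{\,a}\oplus\Z_p[G]^b$, with trivial action on
$\Z_p$. A lattice is \emph{invertible} if it is a direct summand of a permutation lattice.
\end{definition}

\begin{theorem}\label{reiner} {\bf (Diederichsen, Reiner)}
If $\ell=p$, every lattice is a direct sum of copies of $\Z_p$, $\Z_p[G]$ and $\Z_p[\zeta_p]$, where a
generator of $G$ acts on the last one as multiplication by a primitive $p$-th root of unity $\zeta_p$.
\end{theorem}
\begin{proof}
See \cite{cr}, \S 34.
\end{proof}

\begin{lemma}\label{resolution}
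Every finite $\Z_p[G]$-module $M$ fits in an exact sequence
\begin{equation}\label{seq}
0\longrightarrow S\longrightarrow P\longrightarrow M\longrightarrow 0
\end{equation}
in which $P$ is a permutation lattice and $S$ is an invertible lattice.
\end{lemma}
\begin{proof}
Set
$$P=\bigoplus_{m\in M^G}\Z_p\ \oplus\ \bigoplus_{m\in M}\Z_p[G],$$
and send the element $1$ of a summand indexed by $m$ to $m$. Both $P\to M$ and $P^G\to M^G$ are surjective.
The kernel $S$ is a lattice. Since $H^1(G,P)=0$, the cohomology sequence of (\ref{seq}) shows that
$H^1(G,S)=0$.\par
Suppose that $\ell\neq p$. A surjection from a free $\Z_p[G]$-module onto $S$ has a $\Z_p$-linear section,
and averaging over $G$ makes this section equivariant. So $S$ is invertible.\par
Suppose that $\ell=p$. The norm element of $G$ acts as zero on $\Z_p[\zeta_p]$, so that
$$H^1(G,\Z_p[\zeta_p])\cong\Z_p[\zeta_p]/(\zeta_p-1)\neq 0.$$
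Thus $\Z_p[\zeta_p]$ is not a summand of $S$, and $S$ is a permutation lattice by Theorem \ref{reiner}.
\end{proof}

\section{The main Theorem}\label{main}

We can now prove the statement announced in the introduction.

\begin{theorem}\label{result}
Let $F$ be a field and $n$ a positive integer. Suppose that $[F(\mu_q):F]\leq 3$ for each prime power
$q$ which divides $n$ and is invertible in $F$. Then $\Br(F)[n]$ is generated by cyclic algebras of
degree $n$.\par
In particular, $\Br(F)[4]$ is generated by cyclic algebras of degree $4$ for every field $F$.
\end{theorem}

The proof has two steps. The first writes every cohomology class in terms of symbols and their
corestrictions. The second shows that these corestrictions are decomposable. We end by working out the case
$n=4$.

\subsection{Generation by corestrictions}

Let $K/F$ be a Galois extension of prime degree with group $G$, and let $j\geq 1$. Every lattice is then a
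Galois module over $F$. Shapiro's lemma gives, for every $i$, an isomorphism
\begin{equation}\label{shapiro}
H^i(K,\Z_p(j))\longrightarrow H^i(F,\Z_p[G](j)),\qquad z\longmapsto\cores_{K/F}(1\cup z),
\end{equation}
where $1$ is regarded as an element of $H^0(K,\Z_p[G])$.

\begin{lemma}\label{torsionfree}
If $S$ is an invertible lattice, then $H^{j+1}(F,S(j))$ is torsion free.
\end{lemma}
\begin{proof}
By additivity we may assume that $S=\Z_p$ or $S=\Z_p[G]$. The first case is Lemma \ref{h90} for $F$. By
(\ref{shapiro}), the second is Lemma \ref{h90} for $K$.
\end{proof}

\begin{lemma}\label{cores}
Let $M$ be a finite Galois module split by $K$. Then $H^j(F,M(j))$ is generated by the classes
\begin{equation}\label{first}
m\cup(b_1)\cup\dots\cup(b_j),\qquad m\in M^G,\quad b_i\in F^{\times},
\end{equation}
together with the classes
\begin{equation}\label{second}
\cores_{K/F}\bigl(m\cup(x_1)\cup\dots\cup(x_j)\bigr),\qquad m\in M,\quad x_i\in K^{\times}.
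\end{equation}
\end{lemma}
\begin{proof}
Twist the sequence (\ref{seq}) by $\Z_p(j)$. We get an exact sequence
$$H^j(F,P(j))\longrightarrow H^j(F,M(j))\longrightarrow H^{j+1}(F,S(j)).$$
Choose $r\geq 1$ with $p^rM=0$. The middle group is killed by $p^r$, while the right one is torsion free by
Lemma \ref{torsionfree}. Hence the first map is surjective.\par
A summand $\Z_p$ of $P$ with $1\mapsto m$ contributes the classes $m\cup z$ with $z\in H^j(F,\Z_p(j))$. By
(\ref{shapiro}) and the functoriality of corestriction in the coefficients, a summand $\Z_p[G]$ with
$1\mapsto m$ contributes the classes $\cores_{K/F}(m\cup z)$ with $z\in H^j(K,\Z_p(j))$. In both cases
$m\cup z$ depends only on the image of $z$ in cohomology with coefficients $\mu_{p^r}^{\otimes j}$. By Theorem
\ref{normresidue}, this image is a sum of symbols.
\end{proof}

\subsection{Every class is decomposable}

\begin{theorem}\label{general}
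Let $M$ be a finite Galois module over $F$, split by a Galois extension $K/F$ of degree at most $3$. Then for
every $j\geq 1$ all the elements of $H^j(F,M(j))$ are decomposable.
\end{theorem}
\begin{proof}
If $K=F$, then $M$ is a direct sum of trivial modules $\Z/p^r$, and we apply Theorem \ref{normresidue}.\par
Otherwise $[K:F]$ is prime, and it suffices to consider the generators given by Lemma \ref{cores}. The class
(\ref{first}) is decomposable, with $\xi=m\cup(b_1)$. For fixed $m$, the class (\ref{second}) is the image of
$\{x_1,\dots,x_j\}$ under a homomorphism $K_j^M(K)\to H^j(F,M(j))$. By Lemma \ref{bt} we may therefore assume
that $x_1=u\in K^{\times}$ and $x_i=b_i\in F^{\times}$ for $i\geq 2$. By the projection formula, the class is
then equal to
\begin{equation}\label{final}
\cores_{K/F}\bigl(m\cup(u)\bigr)\cup(b_2)\cup\dots\cup(b_j).
\end{equation}
Its first factor lies in $H^1(F,M(1))$, so it is decomposable.
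\end{proof}

\begin{proof}[Proof of Theorem \ref{result}]
The group $\Br(F)[n]$ is the sum of its subgroups $\Br(F)[q]$, where $q$ runs over the prime powers dividing
$n$, and a cyclic algebra of degree $q$ is Brauer equivalent to one of degree $n$. So we may assume that
$n=q$. If $q$ is a power of the characteristic, we use Theorem \ref{charp}. If not, Theorem \ref{general}
applies to the module $M_q$ of (\ref{dual}), with $K=F(\mu_q)$ and $j=2$. As we saw in section \ref{twisted},
its conclusion says that cyclic algebras of degree $q$ generate $\Br(F)[q]$.\par
For $n=4$ the hypothesis is empty in characteristic $2$. In any other characteristic it holds because
$[F(\sqrt{-1}):F]\leq 2$.
\end{proof}

\begin{cor}\label{cases}
The group $\Br(F)[n]$ is generated by cyclic algebras of degree $n$ in each of the following cases:
\begin{enumerate}
\item $F$ is arbitrary and $n$ divides $60$;
\item $F$ contains a real closed field and $n$ is arbitrary;
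\item $n=8$ and one of $-1$, $2$, $-2$ is a square in $F$;
\item $n=9$ and $F$ contains a primitive cube root of unity.
\end{enumerate}
In these cases, every central simple $F$-algebra of period dividing $n$ is split by a finite abelian extension
of $F$ of exponent dividing $n$.
\end{cor}
\begin{proof}
In (1), Theorem \ref{result} handles $\Br(F)[12]$. The group $\Br(F)[5]$ is generated by cyclic algebras of
degree $5$, by \cite{matzri} in characteristic different from $5$ and by Theorem \ref{charp} in characteristic
$5$. In (2), the field $F(\sqrt{-1})$ contains all roots of unity. In (3) we may assume that the characteristic
is not $2$, and then $F(\mu_8)=F(\sqrt{-1},\sqrt{2})$ has degree at most $2$. In (4), $F(\mu_9)$ has degree at
most $3$. Finally, a tensor product of algebras $(\chi_i,b_i)$ is split by the compositum of the cyclic fields
defined by the $\chi_i$.
\end{proof}

The number of generators needed can be bounded independently of the field.

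\begin{cor}
For every $N$ there is an integer $c(N)$ such that, over any field, a central simple algebra of degree $N$ and
period dividing $4$ is Brauer equivalent to a tensor product of $c(N)$ cyclic algebras of degree $4$.
\end{cor}
\begin{proof}
Suppose that for each $c\geq 1$ there is such an algebra $A_c$, over a field $F_c$, for which $c$ factors do not
suffice. Let $A$ and $F$ be the ultraproducts of the $A_c$ and of the $F_c$ along a nonprincipal ultrafilter.
Being central simple of degree $N$ with split fourth tensor power is a first order condition on structure
constants. So $A$ has this property over $F$. By Theorem \ref{result}, there is an isomorphism
$$M_{4^s}(A)\cong M_N(B_1\otimes\dots\otimes B_s)$$
for some $s$ and some cyclic algebras $B_i$ of degree $4$. For fixed $s$, the existence of the $B_i$ and of the
isomorphism is again a first order condition. By {\L}o\'s's theorem it holds for $A_c$ for some $c\geq s$. Adding
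$c-s$ split factors gives a contradiction.
\end{proof}

\subsection{An example}

We make the generators explicit in the situation of \cite{abgv}, Problem 3.3. Let $F$ be a field of
characteristic different from $2$ in which $-1$ is not a square, and let $K=F(i)$ with $i^2=-1$.\par
Let $a=1+s^2$, with $s\in F$, be a nonsquare. The norm of $a+\sqrt{a}$ from $F(\sqrt a)$ to $F$ equals $as^2$.
By the classical criterion for cyclic quartic fields,
$$L_a=F\Bigl(\sqrt{a+\sqrt{a}}\Bigr)$$
is a cyclic extension of degree $4$ with quadratic subfield $F(\sqrt a)$. Choose a character
$\chi_a\in H^1(F,\Z/4)$ which defines it.

\begin{cor}
Under these assumptions, $\Br(F)[4]$ is generated by the quaternion algebras and by the algebras $(\chi_a,b)$,
where $a=1+s^2$ is a nonsquare and $b\in F^{\times}$.
\end{cor}
\begin{proof}
The module $M_4$ is cyclic of order $4$, and the nontrivial element of $\Gal(K/F)$ acts on it by $-1$. Its
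invariants have order $2$. So in (\ref{first}) the character $m\cup(b_1)$ has order at most $2$, and these
generators are classes of quaternion algebras.\par
By (\ref{final}), the remaining generators may be taken to be $\psi_u\cup(b)$, where
$\psi_u=\cores_{K/F}(m\cup(u))$, the element $m$ generates $M_4$, and $u=x+iy\in K^{\times}$. The reduction of
$\psi_u$ modulo $2$ is the square class of $N_{K/F}(u)=x^2+y^2$. If this class is trivial, then $\psi_u$ has order
at most $2$ and we get a quaternion algebra. If not, then $x\neq 0$ and it is the square class of
$a=1+(y/x)^2$. The characters $\psi_u$ and $\chi_a$ then agree modulo $2$, so their difference has order at most
$2$. Hence $\psi_u\cup(b)$ and $\chi_a\cup(b)$ differ by the class of a quaternion algebra.
\end{proof}

The quaternion algebras cannot be left out of this list: over $\R$ every $1+s^2$ is a square, whereas
$\Br(\R)[4]=\Z/2$.

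\end{document}
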